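\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\def\R{\mathbb{R}}
\def\a{\alpha}
\def\d{\delta}
\def\La{\Lambda}
\newcommand{\dimA}{\dim_{\mathrm{A}}}
\newcommand{\dimN}{\dim_{\mathrm{Nag}}}
\newcommand{\Cdim}{\operatorname{Cdim}_{\mathrm{A}}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{The least dimension in Assouad's embedding theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,d)$ be a metric space, let $\a\in(0,1)$, and let $N$ be an integer greater than twice the Nagata dimension of $X$. We show that $(X,d^{\a})$ has a bi-Lipschitz embedding in $\R^N$ if and only if the Assouad dimension of $X$ is less than $\a N$. This gives the exact optimal dimension in Assouad's theorem. We also show that $(\R^n,|\cdot|^{\a})$ has a bi-Lipschitz embedding in $\R^N$ if and only if $n<\a N$.
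\end{abstract}

\maketitle

\section{Introduction}

For $\a\in(0,1)$, the $\a$-\emph{snowflake} of a metric space $(X,d)$ is the space $X^{\a}=(X,d^{\a})$. Assouad \cite{As} proved that every snowflake of a doubling space has a bi-Lipschitz embedding in some $\R^N$. In the same paper he took up the problem of finding the least $N$, and he solved it for an interval, where the answer is the least integer greater than $1/\a$. The general bound was lowered in \cite{GKL} and \cite{ABN}. Naor and Neiman \cite{NN} showed that, for all $\a\in(\frac12,1)$, a universal multiple of the logarithm of the doubling constant suffices; see also \cite{DS}. These results give the order of magnitude of the optimal dimension but not its value.

The exact results known to us concern special spaces. An ultrametric space has a bi-Lipschitz embedding in $\R^N$ if and only if its Assouad dimension is less than $N$ \cite{LM}, \cite{Luo}. The same holds for metric quasicircles when $N=2$ \cite{HM}. David and Toro \cite{DT} embedded $(\R^n)^{\a}$ in $\R^{n+1}$ for $\a$ close to $1$. For general spaces, G.~C.~David \cite{Da} found the sharp dimension in a version of Assouad's theorem in which the maps need not be injective.

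In this paper we determine the optimal dimension. Here $\dimA$ denotes Assouad dimension.

\begin{thm}\label{thm:formula}
Let $s\geq0$ and $\a\in(0,1)$. The least $N$ such that $X^{\a}$ has a bi-Lipschitz embedding in $\R^N$ for every metric space $X$ with $\dimA X\leq s$ is
\[ \max\{\lfloor s/\a\rfloor,\ 2\lfloor s\rfloor\}+1.\]
\end{thm}

The two terms come from two different obstructions. The first is one of size, since $\dimA X^{\a}=\a^{-1}\dimA X$. The second is topological, since some $m$-dimensional polyhedra do not embed in $\R^{2m}$. What happens for an individual space? The topological obstruction is governed by the Nagata dimension $\dimN X$, an integer which is at most $\dimA X$. Once this obstruction is excluded, only size matters.

\begin{thm}\label{thm:main}
Let $X$ be a metric space, $\a\in(0,1)$ and $N\geq2\dimN X+1$. The following are equivalent.
\begin{enumerate}
\item $X^{\a}$ has a bi-Lipschitz embedding in $\R^N$.
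\item $\dimA X<\a N$.
\end{enumerate}
If $\a\leq\frac12$, they are equivalent for every $X$ and every $N\geq1$.
\end{thm}

When $\a>\frac12$ and $N\leq2\dimN X$, the answer depends on the topology of $X$, and we do not give a general criterion. We do settle this range for Euclidean spaces, which completes Assouad's result for the interval.

\begin{thm}\label{thm:euclid}
Let $n\geq1$ and $\a\in(0,1)$. Then $(\R^n)^{\a}$ has a bi-Lipschitz embedding in $\R^N$ if and only if $n<\a N$.
\end{thm}

For example, $\R^3$ contains a bi-Lipschitz copy of $(\R^2)^{\a}$ for every $\a\in(\frac23,1)$.

Theorem \ref{thm:main} also gives a quasisymmetric form of the Menger--N\"obeling theorem, and a dimension bound in the embedding theorem of Bonk and Schramm \cite{BS}. Let $\Cdim X$ be the infimum of the Assouad dimensions of the quasisymmetric images of $X$.

\begin{cor}\label{cor:qs}
Let $X$ be a metric space and $G$ a non-elementary hyperbolic group.
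\begin{enumerate}
\item If $N>\max\{\Cdim X,\,2\dimN X\}$, then $X$ embeds quasisymmetrically in $\R^N$.
\item If $N>\max\{\Cdim\partial G,\,2\dim_{\mathrm{top}}\partial G\}$, then $G$ embeds quasi-isometrically in the real hyperbolic space $\mathbb{H}^{N+1}$.
\end{enumerate}
\end{cor}

In both cases an embedding can exist only if $N$ is at least the conformal dimension. Hence the corollary gives the least $N$ whenever the first term of the maximum is the larger one and is not an integer.

Our use of long windows of scales has a parallel in the work of Vellis \cite{Ve} on weak chord-arc curves. The length of such a curve may grow by a constant factor across each window of scales $[r^2,r]$. These factors can make the curve non-rectifiable, yet for quasicircles they leave the Assouad dimension equal to $1$ \cite[Theorem 1.3]{Ve}. The examples in \cite[Section 5]{Ve} are made by applying the costly snowflake step only at sparse generations. We use similar accounting to build embeddings. Within a long window of scales we use a construction which is efficient but has a defect, and we repair the defect only once, at the end of the window. The cost of the repair is smaller than any power of the ratio of the window, so it does not affect the critical exponent. Unlike in \cite{Ve}, all our windows have the same ratio, which keeps the limit bi-Lipschitz.

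For Theorem \ref{thm:main}, the efficient construction is a random map, its defect is that sheets cross, and the repair is general position. Random placement followed by a local perturbation was used by Gromov and Guth \cite{GG} for thick embeddings of complexes. The use of the local lemma for snowflake embeddings is taken from \cite{GKL}, \cite{ABN} and \cite{NN}, and our moment estimate is a discrete form of Berman's local nondeterminism \cite{Be}. For Theorem \ref{thm:euclid}, the efficient construction is folding, its defect is an error in the induced metric, and the repair is one stage of the construction of Nash \cite{Na} and Kuiper \cite{Ku}.

\medskip

Section \ref{sec:window} introduces an index that counts overlapping sheets and treats a single window of scales. Theorem \ref{thm:main}, Theorem \ref{thm:formula} and Corollary \ref{cor:qs} are proved in Section \ref{sec:proofs}. The snowflake hypersurfaces needed for Theorem \ref{thm:euclid} are built in Section \ref{sec:snow}.

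\section{Preliminaries}

\subsection{Definitions and notation}
All metric spaces are nonempty. A set is $r$-\emph{separated} if its distinct points are at distance at least $r$. The \emph{Assouad dimension} of $X$ is the infimum of all $s>0$ for which there is $C_0\geq1$ such that
\begin{equation}\label{eq:A}
\#\big(Y\cap\overline{B}(x,t)\big)\leq C_0(t/r)^s
\end{equation}
whenever $x\in X$, $0<r\leq t$ and $Y\subset X$ is $r$-separated.

The \emph{Nagata dimension} of $X$ is the least integer $m\geq0$ for which there is $c_0\geq1$ such that, for every $r>0$, some cover $\{U_v\}$ of $X$ satisfies
\begin{equation}\label{eq:N}
\diam U_v\leq c_0r\quad\text{and}\quad\#\{v\colon U_v\cap E\neq\emptyset\}\leq m+1\ \text{ if }\diam E\leq r.
\end{equation}
Conditions (\ref{eq:A}) and (\ref{eq:N}) pass to subsets and to rescalings of $X$ with the same constants.

An embedding $f$ between metric spaces is \emph{quasisymmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$ such that $d(x,y)\leq t\,d(x,z)$ implies $d(f(x),f(y))\leq\eta(t)\,d(f(x),f(z))$.

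We write $a\lesssim b$ if $a\leq Cb$, and $a\simeq b$ if $a\lesssim b\lesssim a$. The dependence of $C$ is stated in each section. For maps, an inequality such as $|f-g|\leq a$ is meant at every point. Matrices carry the operator norm.

We use the Lov\'asz local lemma in the following form.

\begin{lem}[{\cite[Corollary 5.1.2]{AS}}]\label{lem:LLL}
Consider finitely many events, each of probability at most $p$. Suppose that each is independent of the family of all the others, with at most $\Delta$ exceptions. If $ep(\Delta+1)\leq1$, then with positive probability none of the events occurs.
\end{lem}

\subsection{Geometry of covers}
A set $E\subset\R^N$ is \emph{porous} if there is $c>0$ such that every ball in $\R^N$, of any radius $r$, contains a ball of radius $cr$ that misses $E$. We need three known facts.

\begin{lem}\label{lem:known}
\begin{enumerate}
\item \cite[Theorem 1.1]{LR} Every metric space $X$ satisfies $\dimN X\leq\dimA X$.
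\item \cite[Theorem 1.2]{LS} Quasisymmetric homeomorphisms preserve the Nagata dimension.
\item \cite[Theorem 5.2]{Lu} A set $E\subset\R^N$ is porous if and only if $\dimA E<N$.
\end{enumerate}
\end{lem}

The next lemma reduces our problem to finite spaces.

\begin{lem}\label{lem:finite}
Let $D\geq1$. Suppose that every finite subset of $X$ has a map $f$ into $\R^N$ with
\begin{equation}\label{eq:bilip}
d(x,y)^{\a}\leq|f(x)-f(y)|\leq D\,d(x,y)^{\a}\quad\text{for all }x,y.
\end{equation}
Then $X$ has such a map.
\end{lem}

\begin{proof}
Fix $x_0\in X$. For each finite set $Y\ni x_0$, the maps that satisfy (\ref{eq:bilip}) on $Y$ form a nonempty closed subset of the compact space $\prod_{x\in X}\overline{B}(0,D\,d(x,x_0)^{\a})$. These subsets have the finite intersection property.
\end{proof}

\begin{lem}\label{lem:partition}
Let $X$ be a finite space satisfying (\ref{eq:A}) and (\ref{eq:N}). There are a finite set $V$, points $z_v\in X$ and functions $\varphi_v\geq0$, $v\in V$, with $\sum_v\varphi_v=1$ and the following properties. The constants depend only on $C_0,s,c_0,m$.
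\begin{enumerate}
\item The set $\sigma(x)=\{v\colon\varphi_v(x)>0\}$ has at most $m+1$ elements, and $d(x,z_v)<\frac12$ for $v\in\sigma(x)$.
\item $\sum_v|\varphi_v(x)-\varphi_v(y)|\lesssim d(x,y)$.
\item $\#\{v\colon d(x,z_v)\leq t\}\lesssim t^s$ for all $x\in X$ and $t\geq1$.
\end{enumerate}
\end{lem}

\begin{proof}
Take a cover by nonempty sets as in (\ref{eq:N}) with $r=1/(2c_0+1)$, and choose $z_v\in U_v$. Put
\[ \psi_v(x)=\max\{0,\,1-2r^{-1}\dist(x,U_v)\},\qquad\varphi_v=\psi_v\Big/\sum_w\psi_w .\]
If $\psi_v(x)>0$, then $U_v$ meets $B(x,r/2)$, and \emph{(1)} follows. Since $\sum_w\psi_w\geq1$,
\[ \sum_v|\varphi_v(x)-\varphi_v(y)|\leq2\sum_v|\psi_v(x)-\psi_v(y)|\leq8(m+1)r^{-1}d(x,y).\]
By (\ref{eq:A}), the ball $\overline{B}(x,t)$ is covered by at most $C_0(2t/r)^s$ sets of diameter at most $r$. Each of them contains $z_v$ for at most $m+1$ indices $v$, which gives \emph{(3)}.
\end{proof}

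\section{A weak separation property}\label{sec:window}

In this section $X$ is a finite space satisfying (\ref{eq:A}) and (\ref{eq:N}), and $V,z_v,\varphi_v,\sigma$ are as in Lemma \ref{lem:partition}. We fix an integer $N\geq2m+1$ and a number $\beta$ with
\[ s/N<\beta<1.\]
Unless otherwise stated, constants depend only on $C_0,s,c_0,m,N,\beta$. We work on the window of scales $[1,\La]$, where $\La\geq3$. No constant depends on $\La$.

\subsection{A crowding index}
Let $h\colon X\to\R^N$ and $R\geq1$. Two indices $v,w\in V$, possibly equal, are \emph{neighbors} if
\[ d(z_v,z_w)\leq2\La\quad\text{and}\quad|h(z_v)-h(z_w)|\leq R.\]
Let $M(h,\La,R)$ be the largest number of neighbors of an index. For a constant map this number may be of order $\La^s$. A random perturbation makes it logarithmic.

\begin{lem}\label{lem:spread}
There is $C_1\geq1$, and for each $R\geq1$ there is $C_2=C_2(R)$, with the following property. For every $1$-Lipschitz map $g\colon X\to\R^N$ there is a $C_1$-Lipschitz map $h\colon X\to\R^N$ such that
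\[ |h-g|\leq C_1\La^{\beta}\quad\text{and}\quad M(h,\La,R)\leq C_2\log\La .\]
\end{lem}

\begin{proof}
For each integer $j\geq0$ with $2^j\leq\La$, let $Y_j$ be a maximal $2^j$-separated subset of $X$. For $y\in Y_j$ put
\[ b_{j,y}(x)=\min\{1,\max\{0,\,2-2^{-j}d(x,y)\}\}.\]
Let $\xi_{j,y}$ be independent random vectors, uniformly distributed in the unit ball of $\R^N$, and define
\[ h=g+\sum_j\sum_{y\in Y_j}2^{j\beta}\,b_{j,y}\,\xi_{j,y}.\]
For fixed $j$, the functions $b_{j,y}$ are $2^{-j}$-Lipschitz, and at most $2^sC_0$ of them are nonzero at any point. So the $j$-th inner sum has size $\lesssim2^{j\beta}$ and Lipschitz constant $\lesssim2^{j(\beta-1)}$. Summing over $j$ gives $C_1$, for every outcome of the random choice.

Fix $v\in V$. Let $W=\{w\colon d(z_v,z_w)\leq2\La\}$, and for $w\in W$ let $A_w$ be the event $|h(z_w)-h(z_v)|\leq R$. We claim that, for all $q\geq1$ and $w_1,\dots,w_q\in W$,
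\begin{equation}\label{eq:cond}
\mathbb{P}\Big(\bigcap_{i\leq q}A_{w_i}\Big)\leq\frac{(7R)^N}{(1+\d)^{\beta N}}\,\mathbb{P}\Big(\bigcap_{i<q}A_{w_i}\Big),
\end{equation}
where $\d$ is the distance from $z_{w_q}$ to $S=\{z_v,z_{w_1},\dots,z_{w_{q-1}}\}$.

This is trivial if $\d<3$. Otherwise choose $j\geq0$ with $3\cdot2^j\leq\d<6\cdot2^j$. Since $\d\leq2\La$, we have $2^j\leq\La$. Take $y\in Y_j$ with $d(y,z_{w_q})<2^j$. Then $b_{j,y}(z_{w_q})=1$, while $b_{j,y}$ vanishes on $S$. Condition on all the random vectors except $\xi_{j,y}$. This determines $h|_S$, and hence the events $A_{w_i}$ with $i<q$. The point $h(z_{w_q})$ is still uniformly distributed in a ball of radius $2^{j\beta}$. So the conditional probability of $A_{w_q}$ is at most $(R2^{-j\beta})^N$. As $1+\d\leq7\cdot2^j$, the claim follows.

Because $\beta N>s$, Lemma \ref{lem:partition}(3) gives, for each $x\in X$,
\[ \sum_{w\in V}(1+d(x,z_w))^{-\beta N}\lesssim\sum_{j\geq0}2^{j(s-\beta N)}\lesssim1 .\]
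Since $\#S\leq q$, the sum of $(1+\d)^{-\beta N}$ over all $w_q\in W$ is $\lesssim q$. Let $Z_v=\sum_{w\in W}\mathbf{1}_{A_w}$ be the number of neighbors of $v$. Summing (\ref{eq:cond}) first over $w_q$ and then over the other indices, we get $\mathbb{E}Z_v^q\leq qK\,\mathbb{E}Z_v^{q-1}$ with $K\simeq R^N$. Therefore $\mathbb{E}Z_v^q\leq q!K^q$ and $\mathbb{E}\exp(Z_v/(2K))\leq2$. By Markov's inequality,
\[ \mathbb{P}(Z_v>C_2\log\La)\leq2\La^{-C_2/(2K)}.\]

The variable $Z_v$ depends only on the vectors $\xi_{j,y}$ with $d(y,z_v)\leq4\La$. It is therefore independent of the family of all $Z_w$ with $d(z_v,z_w)>8\La$. The number of remaining indices is $\lesssim\La^s$. If $C_2$ is a sufficiently large multiple of $K$, Lemma \ref{lem:LLL} gives an outcome in which $Z_v\leq C_2\log\La$ for every $v$.
\end{proof}

\subsection{Separation on one window}
We now pull the overlapping sheets apart. Any loss that is polynomial in the crowding index is acceptable, so a crude form of general position is enough.

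\begin{lem}\label{lem:genpos}
Let $h\colon X\to\R^N$ and $M=M(h,\La,R)$. There are points $p_v\in B(h(z_v),1)$, $v\in V$, with the following property. If $W\subset V$ consists of at most $N+1$ mutual neighbors and $\sum_{v\in W}t_v=0$, then
\[ \Big|\sum_{v\in W}t_vp_v\Big|\geq cM^{-N^2}\sum_{v\in W}|t_v|,\]
where $c>0$ depends only on $N$ and $R$.
\end{lem}

\begin{proof}
Order $V$ and choose the points one at a time. An index $v$ has at most $M^N$ nonempty sets of at most $N$ earlier neighbors. The points chosen for such a set have an affine hull of dimension less than $N$. The $\tau$-neighborhood of this hull occupies a fraction at most $C(N)\tau$ of $B(h(z_v),1)$. So, with $\tau=c(N)M^{-N}\leq1$, we can choose $p_v$ in this ball at distance at least $\tau$ from all these hulls.

Let $W=\{v_0<\dots<v_k\}$ be as in the statement. We may assume $1\leq k\leq N$. Let $T$ be the $N\times k$ matrix with columns $p_{v_i}-p_{v_0}$, $1\leq i\leq k$. The product of its singular values is the product of the distances from $p_{v_i}$ to the affine hull of $p_{v_0},\dots,p_{v_{i-1}}$, and so is at least $\tau^N$. Each singular value is at most $B=\sqrt{N}(R+2)$. Hence the smallest is at least $\tau^NB^{1-N}$. Finally, $\sum t_vp_v=Tt'$, where $t'=(t_{v_1},\dots,t_{v_k})$ satisfies $2\sqrt{N}|t'|\geq\sum|t_v|$.
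\end{proof}

\begin{lem}\label{lem:separate}
There is $C_3\geq1$ with the following property. For every $1$-Lipschitz map $g\colon X\to\R^N$ there is a $C_3$-Lipschitz map $h'\colon X\to\R^N$ such that $|h'-g|\leq C_3\La^{\beta}$ and
\begin{equation}\label{eq:weaksep}
|h'(x)-h'(y)|\geq C_3^{-1}(\log\La)^{-N^2}\quad\text{whenever }1\leq d(x,y)\leq\La .
\end{equation}
\end{lem}

\begin{proof}
Take $h$ from Lemma \ref{lem:spread} with $R=6C_1$, take the points $p_v$ from Lemma \ref{lem:genpos}, and set
\[ h'(x)=\sum_v\varphi_v(x)p_v .\]
For $v\in\sigma(x)$ we have $|p_v-h(x)|\leq1+C_1/2\leq2C_1$. Hence $|h'-h|\leq2C_1$. This bounds $|h'-g|$, and it gives the Lipschitz estimate when $d(x,y)\geq1$. When $d(x,y)<1$, write
\[ h'(x)-h'(y)=\sum_{v\in\sigma(x)\cup\sigma(y)}(\varphi_v(x)-\varphi_v(y))(p_v-h(x)).\]
Here $|p_v-h(x)|\leq3C_1$, so the Lipschitz estimate follows from Lemma \ref{lem:partition}(2).

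Now let $1\leq d(x,y)\leq\La$. In proving (\ref{eq:weaksep}) we may assume $|h'(x)-h'(y)|<1$. Then $|h(x)-h(y)|\leq5C_1$. Any two indices $v,w$ in $W=\sigma(x)\cup\sigma(y)$ therefore satisfy
\[ d(z_v,z_w)\leq\La+1\quad\text{and}\quad|h(z_v)-h(z_w)|\leq6C_1,\]
so they are neighbors. Also $\#W\leq2m+2\leq N+1$. By Lemma \ref{lem:partition}(1), the sets $\sigma(x)$ and $\sigma(y)$ are disjoint. Thus the numbers $t_v=\varphi_v(x)-\varphi_v(y)$ satisfy $\sum t_v=0$ and $\sum|t_v|=2$. Lemma \ref{lem:genpos} yields $|h'(x)-h'(y)|\geq2c(C_2\log\La)^{-N^2}$.
\end{proof}

If the window is long, the logarithmic loss in (\ref{eq:weaksep}) is absorbed by an arbitrarily small change of exponent.

\begin{prop}\label{prop:window}
Let $\a\in(\beta,1)$. There is $\La$ with $\La^{\a}\geq2$, depending only on $C_0,s,c_0,m,N,\beta,\a$, such that for every $1$-Lipschitz map $g\colon X\to\R^N$ there is $g'\colon X\to\R^N$ with the following properties.
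\begin{enumerate}
\item $|g'-g|\leq\La^{\a}$.
\item $g'$ is $\La^{1-\a}$-Lipschitz.
\item $|g'(x)-g'(y)|\geq8$ whenever $1\leq d(x,y)\leq\La$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\theta=\frac12\min\{\a-\beta,1-\a\}$. Choose $\La\geq3$ so large that $\La^{\a}\geq2$ and
\[ C_3\La^{\theta+\beta}\leq\La^{\a},\qquad C_3\La^{\theta}\leq\La^{1-\a},\qquad\La^{\theta}\geq8C_3(\log\La)^{N^2}.\]
Apply Lemma \ref{lem:separate} to $\La^{-\theta}g$ and put $g'=\La^{\theta}h'$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

In Theorem \ref{thm:main}, the implication from \emph{(2)} to \emph{(1)} is Proposition \ref{prop:suff}, which we prove by passing from one window to the next. The converse is Lemma \ref{lem:nec}, and it needs no assumption on the Nagata dimension. Theorem \ref{thm:formula} is deduced in Section \ref{sec:nec} and Corollary \ref{cor:qs} in Section \ref{sec:qs}.

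\subsection{Construction of the embedding}

\begin{prop}\label{prop:suff}
If $\a\in(0,1)$, $\dimA X<\a N$ and $N\geq2\dimN X+1$, then $X^{\a}$ has a bi-Lipschitz embedding in $\R^N$.
\end{prop}

\begin{proof}
Let $m=\dimN X$, and choose $s,\beta$ with $\dimA X<s<\beta N<\a N$. Fix constants for (\ref{eq:A}) and (\ref{eq:N}), and let $\La$ be as in Proposition \ref{prop:window}. We produce an embedding whose distortion depends only on $\La$ and $\a$. By Lemma \ref{lem:finite} and rescaling, we may assume that $X$ is finite and $\diam X\leq1$.

Put $r_k=\La^{-k}$ and $f_0=0$. For $k\geq1$ we construct $f_k\colon X\to\R^N$ such that
\begin{enumerate}
\item[(i)] $|f_k-f_{k-1}|\leq r_{k-1}^{\a}$;
\item[(ii)] $f_k$ is $r_{k+1}^{\a-1}$-Lipschitz;
\item[(iii)] $|f_k(x)-f_k(y)|\geq8r_k^{\a}$ whenever $r_k\leq d(x,y)\leq r_{k-1}$.
\end{enumerate}
Note that (ii) holds for $k=0$. If it holds for $k-1$, then $g=r_k^{-\a}f_{k-1}$ is $1$-Lipschitz on $(X,d/r_k)$. Proposition \ref{prop:window}, applied to this space, gives a map $g'$, and $f_k=r_k^{\a}g'$ satisfies (i)--(iii).

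By (i) and $\La^{\a}\geq2$, the maps $f_k$ converge to a map $f$ with $|f-f_k|\leq2r_k^{\a}$ for all $k\geq0$. Given $x\neq y$, choose $k\geq1$ with $r_k\leq d(x,y)\leq r_{k-1}$. By (iii),
\[ |f(x)-f(y)|\geq8r_k^{\a}-4r_k^{\a}\geq4\La^{-\a}d(x,y)^{\a}.\]
By (ii) for $f_{k-1}$,
\[ |f(x)-f(y)|\leq r_k^{\a-1}r_{k-1}+4r_{k-1}^{\a}\leq5\La\,d(x,y)^{\a}.\qedhere\]
\end{proof}

\subsection{Assouad dimension}\label{sec:nec}
The necessity of the strict inequality is a standard consequence of porosity. We include the argument.

\begin{lem}\label{lem:nec}
If $\a\in(0,1)$ and $X^{\a}$ has a bi-Lipschitz embedding in $\R^N$, $N\geq1$, then $\dimA X<\a N$.
\end{lem}

\begin{proof}
Let $f$ satisfy (\ref{eq:bilip}). Since $\dimA f(X)=\a^{-1}\dimA X$, by Lemma \ref{lem:known}(3) it suffices to show that $f(X)$ is porous. Suppose that it is not, and let $k\geq2$. Then there is a ball $B(a,r)$ in which every ball of radius $r/(4k)$ meets $f(X)$. Fix a unit vector $e$, and choose $x_0,\dots,x_k\in X$ with $f(x_i)$ within $r/(4k)$ of $a+\frac{ir}{2k}e$. Then $|f(x_i)-f(x_{i-1})|\leq r/k$ and $|f(x_k)-f(x_0)|\geq r/4$. The triangle inequality in $X$ gives
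\[ \Big(\frac{r}{4D}\Big)^{1/\a}\leq d(x_0,x_k)\leq k\Big(\frac rk\Big)^{1/\a},\]
which is false for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The equivalence follows from Proposition \ref{prop:suff} and Lemma \ref{lem:nec}. If $\a\leq\frac12$ and \emph{(2)} holds, then $N>2\dimA X\geq2\dimN X$ by Lemma \ref{lem:known}(1), so Proposition \ref{prop:suff} again applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:formula}]
Let $N$ be the stated number and let $\dimA X\leq s$. Then $s<\a N$. By Lemma \ref{lem:known}(1), $\dimN X\leq\lfloor s\rfloor$. Hence Proposition \ref{prop:suff} applies.

Conversely, suppose that $N$ works for all such $X$. A two-point space shows that $N\geq1$, which settles the case $s=0$. For $s>0$, give $\{0,1\}^{\mathbb{N}}$ the metric $2^{-k/s}$, where $k$ is the first place at which two sequences differ. This space has Assouad dimension $s$, so $N>s/\a$ by Lemma \ref{lem:nec}. If $m=\lfloor s\rfloor\geq1$, consider the $m$-skeleton of a Euclidean $(2m+2)$-simplex. Its Assouad dimension is $m$. By the van Kampen--Flores theorem \cite[Theorem 5.1.1]{Ma}, it has no topological embedding in $\R^{2m}$. Thus $N>2m$.
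\end{proof}

\subsection{Quasisymmetric embeddings}\label{sec:qs}

\begin{proof}[Proof of Corollary \ref{cor:qs}]
For \emph{(1)}, choose a quasisymmetric image $Y$ of $X$ and $\a<1$ with $\dimA Y<\a N$. By Lemma \ref{lem:known}(2) and Proposition \ref{prop:suff}, $Y^{\a}$ has a bi-Lipschitz embedding in $\R^N$. The identity $Y\to Y^{\a}$ is quasisymmetric, and so is the composite map $X\to\R^N$.

For \emph{(2)}, give $\partial G$ a visual metric. Buyalo and Lebedeva \cite{BL} proved that its capacity dimension, which for a bounded space is the Nagata dimension, equals its topological dimension. By \emph{(1)}, $\partial G$ embeds quasisymmetrically in $\R^N$ and hence, being bounded, in $\mathbb{S}^N$. Finally, $G$ embeds quasi-isometrically in $\mathbb{H}^{N+1}$ if and only if $\partial G$ embeds quasisymmetrically in $\mathbb{S}^N$; see \cite[Sections 6--8]{BS} or \cite[Chapters 5 and 7]{BuS}.
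\end{proof}

\section{Homogeneous snowflakes in codimension one}\label{sec:snow}

We turn to Theorem \ref{thm:euclid}. The main case is $N=n+1$. General position is of no use there, so the sheets must be kept apart at every step. In this section constants depend only on $n$, unless otherwise stated.

We start with a planar curve. Fix a smooth Jordan arc from $(0,0)$ to $(1,0)$ which is vertical near its endpoints and whose interior lies in $[0,1]\times(0,\infty)$. Let $b$ be its length. For $L\geq b+1$, join the segments $\{i\}\times[0,L-b]$, $i\in\mathbb{Z}$, alternately at the top by a translate of this arc and at the bottom by a reflected translate. Parametrize the resulting curve by arc length as $\zeta$, from left to right, with $\zeta(0)=0$.

Then $\zeta(t+2L)=\zeta(t)+(2,0)$, and so $|\zeta(t)-(t/L,0)|\leq4L$. The local shape of $\zeta$ does not depend on $L$. Hence each derivative of $\zeta$ is bounded and $|\zeta(t)-\zeta(t')|\gtrsim\min\{|t-t'|,1\}$, uniformly in $L$.

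Put $(\gamma_1,\gamma_2)(t)=\zeta(4Lt)/(4L)$. For $1\leq i\leq n$ define $P_i\colon\R^n\to\R^n\times[-1,1]$ by
\[ P_i(x)=(x_1,\dots,x_{i-1},\gamma_1(x_i),x_{i+1},\dots,x_n,\gamma_2(x_i)).\]
Let $S_i$ be the linear map of $\R^n$ that multiplies the $i$-th coordinate by $L$. For $1\leq j\leq n+2$ and some $c_1\in(0,1]$ independent of $L$, we have
\begin{gather}
DP_i^TDP_i=I,\qquad|D^jP_i|\lesssim L^{j-1},\qquad|P_i(S_ix)-(x,0)|\leq1,\label{eq:P1}\\
|P_i(x)-P_i(y)|\geq c_1\min\{|x-y|,1/L\}.\label{eq:P2}
\end{gather}
Set $R_0=40/c_1$.

A smooth map $u\colon\R^n\to\R^{n+1}$ is \emph{$(\d,k)$-flat} if
\[ |Du^TDu-I|\leq\d\quad\text{and}\quad|D^ju|\leq\d\quad\text{for }2\leq j\leq k.\]
Let $\ell\geq2$, and let $A$ be a diagonal matrix with diagonal entries at least $\ell$. We say that $u^+$ \emph{refines $u$ with factors $(A,\ell)$} if
\begin{enumerate}
\item[(a)] $|\ell^{-1}u^+(Ax)-u(x)|\leq2$ for all $x$;
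\item[(b)] $|u^+(Ax)-u^+(Ay)|\geq10$ whenever $|x-y|\leq R_0\leq|A(x-y)|$.
\end{enumerate}

\subsection{Folding}
One fold stretches one direction by the factor $L$. It worsens the flatness by a factor that does not depend on $L$.

\begin{lem}\label{lem:fold}
There are $\d_0\in(0,1/R_0]$ and $C_4\geq1$ with the following property. Let $0<\d\leq\d_0$, $3\leq k\leq n+2$, $1\leq i\leq n$, $L\geq b+1$ and $\ell=L/\d$. Then every $(\d,k)$-flat map has a $(C_4\d,k-1)$-flat refinement with factors $(\ell S_i,\ell)$.
\end{lem}

\begin{proof}
Let $\nu$ be a unit normal field of the given map $u$. On $\R^n\times[-1,1]$ put $U(x,t)=u(x)+t\nu(x)$. Since $\nu$ is a smooth function of $Du$, we have $|D^j\nu|\lesssim\d$ for $1\leq j\leq k-1$. Therefore
\[ |DU^TDU-I|\lesssim\d\quad\text{and}\quad|D^jU|\lesssim\d\quad\text{for }2\leq j\leq k-1.\]
If $\d_0$ is small, then $U$ is $2$-Lipschitz and, by Taylor's formula,
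\begin{equation}\label{eq:U}
|U(p)-U(p')|\geq\tfrac12|p-p'|\quad\text{whenever }|p-p'|\leq R_0+2 .
\end{equation}

Define $u^+(x)=\ell\,U(P_i(x/\ell))$. By (\ref{eq:P1}) and the chain rule, $|(Du^+)^TDu^+-I|\lesssim\d$, and $|D^ju^+|\lesssim(L/\ell)^{j-1}\leq\d$ for $2\leq j\leq k-1$. This is the required flatness.

With $A=\ell S_i$ we have $\ell^{-1}u^+(Ax)=U(P_i(S_ix))$. Since $u(x)=U(x,0)$, property (a) follows from (\ref{eq:P1}). For $x,y$ as in (b), the points $P_i(S_ix)$ and $P_i(S_iy)$ are at distance at most $R_0+2$. By (\ref{eq:U}) and (\ref{eq:P2}),
\[ |u^+(Ax)-u^+(Ay)|\geq\tfrac12c_1\min\{|A(x-y)|,1/\d\}\geq\tfrac12c_1R_0=20.\qedhere\]
\end{proof}

\subsection{Correction of the metric}
The next lemma restores the flatness at a cost which does not involve $L$. It is one stage of the Nash--Kuiper construction, with the corrugation written as in \cite{CDS}. We give the proof because we need uniform bounds.

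\begin{lem}\label{lem:correct}
There are $q\in(1,2]$ and $\d_1\in(0,\frac18]$ with the following property. For each $\d\in(0,1)$ there is $\ell_0=\ell_0(n,\d)$ such that, for all $\ell\geq\ell_0$, every $(\d_1,2)$-flat map has a $(\d,n+2)$-flat refinement with factors $(q\ell I,\ell)$.
\end{lem}

\begin{proof}
The function $J(\omega)=\frac1{2\pi}\int_0^{2\pi}\cos(\omega\sin t)\,dt$ satisfies $J(0)=1$ and $J'<0$ on $(0,1]$. So, for small $\rho>0$, the equation $J(\omega)=(1+\rho^2)^{-1/2}$ has a smooth solution $\omega=\omega(\rho)\in(0,1)$, which tends to $0$ with $\rho$. Define $\Gamma=(\Gamma_1,\Gamma_2)$ by $\Gamma(\rho,0)=0$ and
\[ \partial_t\Gamma(\rho,t)=\sqrt{1+\rho^2}\,\big(\cos(\omega\sin t),\sin(\omega\sin t)\big)-(1,0).\]
Then $\Gamma$ is $2\pi$-periodic in $t$, and
\begin{equation}\label{eq:Gamma}
2\partial_t\Gamma_1+|\partial_t\Gamma|^2=\rho^2 .
\end{equation}
Fix $\kappa\in(0,1)$ so small that $\Gamma$ is defined and $|\partial_t\Gamma|\leq1/(32n^2)$ for $0<\rho\leq3\sqrt{\kappa}$. Put $q=\sqrt{1+\kappa}$ and $\d_1=\min\{\kappa/(20n),1/(8R_0)\}$.

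Let $u$ be $(\d_1,2)$-flat. We first construct a smooth map $w$ such that
\begin{equation}\label{eq:w}
|w-u|\leq1,\quad|Dw-Du|\leq\tfrac14,\quad|Dw^TDw-q^2I|\leq\d,\quad|D^jw|\leq B
\end{equation}
for $2\leq j\leq n+2$, where $B$ depends only on $n$ and $\d$.

Let $w_0$ be the convolution of $u$ with a fixed even mollifier supported in the unit ball. Then $|w_0-u|\leq\d_1$, $|Dw_0-Du|\leq\d_1$ and $|Dw_0^TDw_0-I|\leq5\d_1$. Each derivative of $w_0$ is bounded in terms of $n$ and its order. The matrix $G=\kappa^{-1}(q^2I-Dw_0^TDw_0)$ is within $1/(4n)$ of $I$. With $e_{ij}^{\pm}=(e_i\pm e_j)/\sqrt2$,
\[ G=\sum_i\Big(G_{ii}-\frac{n-1}{2n}\Big)e_i\otimes e_i+\sum_{i<j}\sum_{\pm}\Big(\frac1{2n}\pm G_{ij}\Big)e_{ij}^{\pm}\otimes e_{ij}^{\pm}.\]
All coefficients lie in $[\frac1{4n},2]$. We may therefore write
\[ q^2I-Dw_0^TDw_0=\sum_{i=1}^{n^2}a_i^2\,\eta_i\otimes\eta_i,\qquad\frac{\kappa}{4n}\leq a_i^2\leq2\kappa,\]
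with constant unit vectors $\eta_i$ and smooth functions $a_i>0$. Each derivative of $a_i$ is bounded in terms of $n$ and its order.

Suppose that $w_{i-1}$ has been defined, that $|Dw_{i-1}-Du|\leq\frac14$, and that each derivative of $w_{i-1}$ is bounded in terms of $n$, $\d$ and its order. Let $\nu$ be a unit normal field of $w_{i-1}$ and put
\[ \xi=Dw_{i-1}(Dw_{i-1}^TDw_{i-1})^{-1}\eta_i .\]
Then $\frac12\leq|\xi|\leq2$, $\xi\perp\nu$ and $Dw_{i-1}^T\xi=\eta_i$. For $\lambda\geq1$ define
\[ w_i=w_{i-1}+\frac1{\lambda}\Big(\Gamma_1\frac{\xi}{|\xi|^2}+\Gamma_2\frac{\nu}{|\xi|}\Big),\]
where $\Gamma$ is evaluated at $(a_i|\xi|,\lambda\,\eta_i\cdot x)$. The first argument stays in a fixed compact subset of $(0,3\sqrt\kappa)$. Hence $w_i=w_{i-1}+O(1/\lambda)$ and
\[ Dw_i=Dw_{i-1}+\Big(\partial_t\Gamma_1\frac{\xi}{|\xi|^2}+\partial_t\Gamma_2\frac{\nu}{|\xi|}\Big)\otimes\eta_i+O(1/\lambda).\]
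By (\ref{eq:Gamma}),
\[ Dw_i^TDw_i=Dw_{i-1}^TDw_{i-1}+a_i^2\,\eta_i\otimes\eta_i+O(1/\lambda).\]
Choose $\lambda$, depending only on $n,\d,i$, so that the three error terms are at most $\d/(16n^2)$. Then $|Dw_i-Dw_{i-1}|\leq1/(8n^2)$, so $|Dw_i-Du|\leq\d_1+\frac18\leq\frac14$ and the induction continues. The map $w=w_{n^2}$ satisfies (\ref{eq:w}).

For $\ell\geq\ell_0=\max\{2,B/\d\}$, put $A=q\ell I$ and $u^+(x)=\ell\,w(A^{-1}x)$. By (\ref{eq:w}), $u^+$ is $(\d,n+2)$-flat and satisfies (a). If $|x-y|\leq R_0$, Taylor's formula gives $|u(x)-u(y)|\geq\frac34|x-y|$, and hence $|w(x)-w(y)|\geq\frac12|x-y|$. Thus $|u^+(Ax)-u^+(Ay)|\geq|A(x-y)|/(2q)$. Since $R_0\geq40$ and $q\leq2$, this gives (b).
\end{proof}

\subsection{The snowflakes}

\begin{proof}[Proof of Theorem \ref{thm:euclid}]
Necessity follows from Lemma \ref{lem:nec}. For sufficiency we distinguish two cases.

\medskip

\emph{Case 1.} Suppose that $N=n+1$, so that $\a/(1-\a)>n$. Let $\d=C_4^{-n}\min\{\d_0,\d_1\}$. Given a $(\d,n+2)$-flat map, apply Lemma \ref{lem:fold} for $i=1,\dots,n$ in turn. At the $i$-th fold use the parameters $C_4^{i-1}\d$ and $k=n+3-i$, and use the same $L$ throughout. The result is $(\d_1,2)$-flat. Lemma \ref{lem:correct}, with any $\ell\geq\ell_0$, then returns a $(\d,n+2)$-flat map. These $n+1$ refinements make up one window.

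Over a window, the scalar factors have product $\mu=B_0L^n\ell$, where $B_0$ depends only on $n$. The matrix factors have product $qL\mu I$. Neither $B_0$ nor $\ell_0$ depends on $L$. So, for $L$ sufficiently large, we may take
\[ \ell=\frac{(qL)^{\a/(1-\a)}}{B_0L^n}\geq\ell_0 .\]
This choice gives $\mu=(qL\mu)^{\a}$. Fix such $L$ and $\ell$. From now on, constants may also depend on $\a$.

Start with $u_0(x)=(x,0)$ and repeat the window indefinitely. We obtain $2$-Lipschitz maps $u_k$ such that $u_{k+1}$ refines $u_k$ with factors $(A_k,\ell_k')$, which are periodic in $k$. Put $T_0=I$, $\mu_0=1$ and
\[ T_{k+1}=A_kT_k,\qquad\mu_{k+1}=\ell_k'\mu_k,\qquad F_k=\mu_k^{-1}\,u_k\circ T_k .\]
When $n+1$ divides $k$, we have $T_k=\mu_k^{1/\a}I$. By periodicity,
\begin{equation}\label{eq:scales}
|T_kz|\simeq\mu_k^{1/\a}|z|\quad\text{and}\quad\mu_{k+1}\simeq\mu_k\quad\text{for all }k\text{ and }z.
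\end{equation}
By (a), $|F_{k+1}-F_k|\leq2/\mu_k$. So $F_k$ converges to a map $F$ with $|F-F_k|\leq4/\mu_k$.

Let $0<|x-y|\leq R_0$, and choose $k\geq0$ with
\[ |T_k(x-y)|\leq R_0<|T_{k+1}(x-y)|.\]
By (b), $|F_{k+1}(x)-F_{k+1}(y)|\geq10/\mu_{k+1}$. Since $u_k$ is $2$-Lipschitz, $|F_k(x)-F_k(y)|\leq2R_0/\mu_k$. Therefore
\[ \frac{2}{\mu_{k+1}}\leq|F(x)-F(y)|\leq\frac{2R_0+8}{\mu_k}.\]
By (\ref{eq:scales}), both bounds are comparable to $|x-y|^{\a}$. Every finite subset of $\R^n$ can be rescaled to have diameter at most $R_0$, so Lemma \ref{lem:finite} gives the embedding.

\medskip

\emph{Case 2.} Suppose that $N>n+1$. Since $\a>n/N=\prod_{j=n}^{N-1}\frac{j}{j+1}$, we can write $\a=\a_n\cdots\a_{N-1}$ with $\frac{j}{j+1}<\a_j<1$. Case 1 gives maps $G_j\colon\R^j\to\R^{j+1}$ with $|G_j(x)-G_j(y)|\simeq|x-y|^{\a_j}$. Their composition $G_{N-1}\circ\dots\circ G_n$ is a bi-Lipschitz embedding of $(\R^n)^{\a}$ in $\R^N$.
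\end{proof}

\end{document}
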